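\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}\newcommand{\GG}{\mathcal G}\newcommand{\II}{\mathcal I}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}\newcommand{\fd}{\mathfrak d}\newcommand{\dd}{\mathrm d}
\begin{document}

\begin{center}
{\LARGE\bf Ageing in the parabolic Anderson model:\\[2mm] from Weibull tails to bounded potentials}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}{\small{\bf Abstract:}
We study the heat equation on $\Z^d$ with an independent, identically distributed potential, under a smoothness condition on the upper tail. The condition admits potentials from all four universality classes of the model, among them the Weibull, Gaussian, double-exponential and uniform laws. We prove that the profile of the solution ages on a linear time scale, with a limit law that depends only on the dimension. We find the almost sure upper envelope of the time until the next change of profile; it exceeds the envelope for Pareto potentials by a factor $\log\log t$. We also prove that, almost surely, two islands carry the solution at all large times, as had been conjectured for Weibull and double-exponential tails.}
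\end{quote}

\section{Introduction}

\subsection{Motivation and overview}

The solution of the parabolic Anderson model concentrates on rare islands where the potential is high, and occasionally moves to a better and more distant island. The model \emph{ages} if the wait for the next move is comparable to the time already elapsed.

For Pareto potentials this picture is well established. K\"onig, Lacoin, M\"orters and Sidorova~\cite{KLMS} showed that two sites almost surely carry the solution. M\"orters, Ortgiese and Sidorova~\cite{MOS} then proved ageing in a weak form, ageing in an almost sure form given by an integral test, and a scaling limit. See~\cite{S26} for recent work on this case.

Lighter tails fall into four universality classes~\cite{HKM}: heavier than double-exponential, double-exponential, almost bounded, and bounded. Localisation in probability and weak ageing are known for Weibull potentials, by Sidorova and Twarowski~\cite{ST} and Fiodorov and Muirhead~\cite{FM}, and for double-exponential tails, by Biskup, K\"onig and dos Santos~\cite{BKS}. The last paper rests on the eigenvalue statistics of~\cite{BK}. An almost sure two cities theorem is conjectured in~\cite{ST} and~\cite{BKS}, and the last two classes are left open in~\cite{BKS}. For Bernoulli obstacles, Ding and Xu~\cite{DX} proved localisation in probability in one ball, and asked for the limit law of the eigenvalues. We know of no almost sure ageing theorem beyond the Pareto case, and of no ageing theorem for a bounded potential.

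This paper treats the four classes together. Theorem~\ref{weak} gives weak ageing, Theorem~\ref{strong} the integral test, Theorem~\ref{cities} the two cities theorem and Theorem~\ref{scaling} the scaling limit.

\subsection{Statement of the main results}

Let $d\ge1$, and let $u$ be the nonnegative solution of
$$\partial_tu=\Delta u+\xi u,\qquad u(0,\cdot)=\delta_0,$$
on $\Z^d$, where $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. The \emph{total mass} is $U(t)=\sum_zu(t,z)$ and the \emph{profile} is $v(t)=u(t,\cdot)/U(t)$. For $\eps\in(0,2)$ the \emph{residual lifetime} is
$$R_\eps(t)=\inf\{s>0\colon\|v(t+s)-v(t)\|_1>\eps\}.$$

Any i.i.d.\ potential can be written as $\xi(z)=G(\log\eta(z))$, with $G$ nondecreasing and $\eta(z)$ independent standard exponential variables. We assume that $G'>0$ near $+\infty$ and that one of the following holds as $s\to\infty$.
\begin{itemize}
\item[(A)] $G$ is $C^1$ near $+\infty$, and for some $\kappa\ge0$ we have $G'(s+r)/G'(s)\to e^{\kappa r}$ for all $r\in\R$.
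\item[(B)] $G$ is $C^2$ near $+\infty$, and either $G''/G'\to-1/\gamma$ for some $\gamma\in(0,\infty)$, or $G''/G'\asymp-e^s$. In the latter case we put $\gamma=0$.
\end{itemize}
If $\xi$ is bounded above, as it always is in case (B), we assume that it is bounded and normalise $G(\infty)=0$. Otherwise we assume $\E e^{c\xi(0)^-}<\infty$ for some $c>0$.

Let $g=G'$ in case (A) and $g=|G|$ in case (B). For large $\La$ let $s_0$ be the largest solution of
\begin{equation}\label{s0}
e^{s}\max\{1,g(s)^{-d/2}\}=\La,\qquad\text{and put}\quad b=g(s_0).
\end{equation}
We write $b_t$ for the value of $b$ at $\La=d\log t$. The radius of an island will be $b_t^{-1/2}$. Here are some examples.
\begin{center}
\begin{tabular}{llll}
 & $-\log\PP\{\xi(0)>x\}$ & case & order of $b_t^{-1/2}$\\ \hline
Weibull & $x^\tau$, $\tau>0$ & (A) & tends to $0$\\
fractional double-exponential & $e^{x^\tau}$, $\tau<1$ & (A) & tends to $0$\\
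double-exponential & $e^{x/\tau}$ & (A) & $1$\\
almost bounded & $e^{x^\tau}$, $\tau>1$ & (A) & $(\log\log t)^{(\tau-1)/2\tau}$\\
almost bounded & $e^{1/|x|}$, $x\uparrow0$ & (A) & $\log\log t$\\
bounded & $|x|^{-\gamma}$, $x\uparrow0$ & (B) & $(\log t)^{1/(d+2\gamma)}$\\
uniform & $-\log|x|$, $x\uparrow0$ & (B) & $(\log t/\log\log t)^{1/d}$
\end{tabular}
\end{center}
Gaussian laws satisfy (A) and Beta laws satisfy (B).

\subsubsection{Ageing: a weak limit theorem}

\begin{thm}\label{weak}
For all $\theta>0$ and $\eps\in(0,2)$,
$$\lim_{t\to\infty}\PP\{R_\eps(t)>\theta t\}=\lim_{t\to\infty}\PP\{\|v(t+\theta t)-v(t)\|_1\le\eps\}=I(\theta)\in(0,1),$$
where
$$I(\theta)=\int_0^\infty\Big(\int_0^xe^{x-s}s^{d-1}\dd s+\int_x^\infty e^{-(s-x)/(1+\theta)}s^{d-1}\dd s\Big)^{-1}x^{d-1}\,\dd x.$$
\end{thm}

Thus the law found in \cite{ST,FM,BKS} persists for almost bounded and bounded potentials.

\subsubsection{Ageing: an almost-sure limit theorem}

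\begin{thm}\label{strong}
Let $\eps\in(0,2)$ and let $h\colon(0,\infty)\to(0,\infty)$ be nondecreasing. Almost surely,
$$\limsup_{t\to\infty}\frac{R_\eps(t)}{th(t)}=
\begin{cases}0&\text{if }\displaystyle\int_3^\infty\Big(\frac{\log\log t}{h(t)}\Big)^d\frac{\dd t}t<\infty,\\[2mm]
\infty&\text{otherwise.}\end{cases}$$
\end{thm}

The Pareto test of~\cite{MOS} has no factor $\log\log t$.

\subsubsection{Localisation and scaling limit}

\begin{thm}[Two cities]\label{cities}
There are $\Z^d$-valued processes $Z^{1}_t,Z^{2}_t$ such that for every $\eps>0$ there is $K<\infty$ with the following property. Almost surely, for all large $t$, the two balls of radius $Kb_t^{-1/2}$ around $Z^1_t$ and $Z^2_t$ have total $v(t)$-mass at least $1-\eps$. The first ball alone has this mass with probability tending to one.
\end{thm}

If $G'\to\infty$, the balls are eventually single sites. This proves the conjecture of~\cite{ST}, for all Weibull parameters, and the complete localisation expected in~\cite{FM} for fractional double-exponential tails. For double-exponential tails it is the statement expected in~\cite{BKS}, under a stronger assumption on the lower tail than is made there.

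Let $X_t$ be a maximiser of $v(t)$, and let $\Pi$ be a Poisson process on $\R^d\times\R$ with intensity $\dd x\,e^{-y}\dd y$.

\begin{thm}\label{scaling}
There are a norm $\alpha$ on $\R^d$ and deterministic $a_T$, $\fd_T\asymp b_T/\log T$ and $r_T=T(\log T)^{O(1)}$ such that the finite-dimensional distributions of
$$\Big(\frac{X_{\theta T}}{r_T},\ \frac{(\theta T)^{-1}\log U(\theta T)-a_T}{\fd_T}\Big),\qquad\theta\ge1,$$
converge to those of $(x_\theta,\,y_\theta-\alpha(x_\theta)/\theta)$, where $(x_\theta,y_\theta)$ maximises $y-\alpha(x)/\theta$ over $\Pi$.
\end{thm}

\begin{rem}
We do not treat arbitrary laws. In particular, laws with an atom at the top of the support, such as the Bernoulli law, and tails between Pareto and Weibull are not covered.
\end{rem}

\subsection{Strategy of the proofs and overview}

Section~\ref{tail} shows that the principal eigenvalue of a small box has a locally exponential tail, at a very fine resolution. Following an idea of~\cite{BK}, we raise the potential along a one-parameter flow. In case (A) the eigenvalue then moves at an almost deterministic speed. In case (B) we do not identify the speed. Instead we show that a small power of the tail is nearly convex, and compute the slopes of its chords by dilating the island.

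Section~\ref{red} reduces the solution to a variational problem. Paths are sorted by the best island they visit, in the spirit of~\cite{GKM,BKS}. The cost of travel is a Green function with the islands removed, as in~\cite{DX}. Given the environment outside the islands, their eigenvalues are independent, which excludes three-way ties.

Section~\ref{secweak} proves Theorems \ref{weak}, \ref{cities} and \ref{scaling}, using the point process method of~\cite{HMS,KLMS,MOS}. Section~\ref{secstrong} proves Theorem~\ref{strong}.

Constants $c,C>0$ may change from line to line. We write $|\cdot|$ for the $\ell^1$-norm on $\R^d$ and $\|\cdot\|$ for the $\ell^2$-norm of functions, and $\|\nabla f\|^2=-\langle f,\Delta f\rangle$.

\section{The tail of the local eigenvalue}\label{tail}

\subsection{Preliminaries}

Let $H=\Delta+\xi$. We write $\la(D)$ for the top of its spectrum on $D\subset\Z^d$ with zero boundary conditions, and $\GG^D_\la=(\la-H|_D)^{-1}$. We use the Combes--Thomas bound
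\begin{equation}\label{CT}
\GG^D_\la(x,y)\le2\mu^{-1}e^{-c(\mu\wedge1)|x-y|}\qquad\text{if }\la\ge\la(D)+\mu.
\end{equation}
For $\|f\|=1$, the Gagliardo--Nirenberg and Nash inequalities give
\begin{equation}\label{GN}
\sum wf^2\le C\|w\|_{2d}\|\nabla f\|^{1/2},\qquad\|f\|_1\ge c\|\nabla f\|^{-d/2}.
\end{equation}
The next lemma collects standard facts, valid for every potential.

\begin{lemma}\label{det}
Let $D$ be finite, with normalised principal eigenfunction $\phi\ge0$.
\begin{itemize}
\item[(a)] For each $k\ge1$, some $D'\subset D$ lies in a cube of side $k$ and has $\la(D')\ge\la(D)-Ck^{-2}$.
\item[(b)] Let $D'\subset D$ and $\la(D')\le\la(D)-\mu$. Then $w=\exp\{c\sqrt{\mu\wedge1}\,\mathrm{dist}(\cdot,D\setminus D')\}-1$ satisfies $\|w\phi\|^2\le1\wedge\mu^{-1}$.
\item[(c)] If $D$ is connected and its second eigenvalue exceeds $x$, there are disjoint $D_1,D_2\subset D$ with $\la(D_1),\la(D_2)>x$.
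\end{itemize}
\end{lemma}

\begin{proof}
For any function $w$ we have, summing over edges,
\begin{equation}\label{IMS}
\langle w\phi,(\la(D)-H)w\phi\rangle=\sum_{\{x,y\}}\phi(x)\phi(y)(w(x)-w(y))^2.
\end{equation}
For (a), sum this over the translates $w_i$ of a bump function on a $k$-cube with $\sum_iw_i^2=1$. In (b) it gives $\mu\|w\phi\|^2\le\frac12(\mu\wedge1)(\|w\phi\|^2+1)$ if $c$ is small. For (c), take the sets where a second eigenfunction is positive and negative; its positive and negative parts are subsolutions there.
\end{proof}

Let $\La$ be large, take $s_0$ and $b$ from \eqref{s0}, and put
$$\rho=1\vee b^{-1/2},\qquad N=\log\La,\qquad\ell=\lceil e^{N^4}\rceil.$$
Then $\rho^de^{s_0}=\La$ and $b=\La^{O(1)}$. In case (A), $\rho=\La^{o(1)}$.

For bounded potentials let $J(w)=-\log\PP\{\xi(0)>-w\}$. In a tiling by cubes of side $k$, call a cube \emph{dense} if $\xi>-k^{-2}$ at more than half of its sites. For large $k$, a union bound and the Poincar\'e inequality on each cube give
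\begin{equation}\label{dense}
\PP\{\text{a given cube is dense}\}\le e^{-k^dJ(k^{-2})/3},\qquad\la(D)\le-ck^{-2}\ \text{ if $D$ avoids all dense cubes.}
\end{equation}
In case (B) we have $wJ'(w)/J(w)=-|G|/G'\to-\gamma$ as $w\downarrow0$. Also $J$ is convex near $0$, because $e^s/G'(s)$ eventually increases. Moreover $\La=\rho^dJ(b)=\rho^{d+2\gamma+o(1)}$.

Fix $\beta\in(0,1/20d)$. In case (B) put $\iota=\rho^{-1/(4\gamma+24)}$ and take $\beta$ so small that $\La^{2d\beta}=o(\iota^{-1/2})$. Let $B$ be a cube of side $\lceil\rho\La^\beta\rceil$, let $n=|B|$, and define
$$p(x)=\PP\{\la(B)>x\},\qquad\fa(L)=\inf\{x\colon p(x)\le e^{-L}\}.$$
Put $\nu=\kappa$ and $\fd=b/\La$ in case (A). Put $\nu=-1/(\gamma+d/2)$ and $\fd=|\nu\fa(\La)|/\La$ in case (B). The goal of this section is the following.

\begin{prop}\label{gumbel}
We have $\fd\asymp b/\La$. Uniformly in $L\in[\La/2,2\La]$ and $w\in[0,1]$,
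$$\fa(L+w)-\fa(L)=(1+o(1))\,w\,\fd\,(L/\La)^{\nu-1}+O(e^{-\La^c}).$$
\end{prop}

We start with rough bounds.

\begin{lemma}\label{rough}
\begin{itemize}
\item[(a)] In case (A), $\fa(\La/3)\ge G(s_0-C)+\rho^{-2}$. In case (B), $-\fa(L)\asymp b$ for $L\in[\La/3,3\La]$.
\item[(b)] Let $Q$ be a cube of side at most $\ell$. Outside an event of probability $e^{-20\La}$, every $D\subset Q$ with $\la(D)\ge\fa(\La/3)$ has a subset $D'$ of diameter at most $\rho\La^{\beta/2}$ with $\la(D')\ge\la(D)-e^{-\La^c}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In case (A), for large $C_1$, we have $\log\eta>s_0-C_1$ throughout a cube of side $\lceil\rho\rceil$ with probability above $e^{-\La/3}$. Hence $\fa(\La/3)\ge G(s_0-C_1)-C\rho^{-2}$. The claim follows because $G'(s_0+r)\sim e^{\kappa r}b$, where $b\ge\rho^{-2}$, and $b\to\infty$ if $\kappa>0$. In case (B), the lower bound on $\fa$ comes from requiring $\xi>-b$ on a cube of side $c\rho$. The upper bound is \eqref{dense} with $k=\lceil C\rho\rceil$.

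(b) Define \emph{defects} as the sites with $\xi>G(s_0-C)$ in case (A), and as the dense cubes of side $\lceil c\rho\rceil$ in case (B). By (a), for suitable constants, a set avoiding all defects has eigenvalue at most $\fa(\La/3)-\rho^{-2}$. Defects are independent and have probability at most $\exp(-\La^{1-o(1)})$. So, outside an event of probability $e^{-20\La}$, at most $\La^{\beta/5}$ of them meet $Q$. The components of their $\rho\La^{\beta/4}$-neighbourhood then have diameter at most $\rho\La^{\beta/2}$. By Lemma~\ref{det}(b), the eigenfunction of $D$ has norm $O(e^{-c\La^{\beta/4}})$ near the boundary of this neighbourhood and outside it. Apply \eqref{IMS} to the indicator of the neighbourhood and choose the best component.
\end{proof}

\paragraph{The flow.}
Put $\eta_1=e^{s_0/2}$, $A=\{z\in B\colon\eta(z)>\eta_1\}$ and $S=\sum_A(\eta-\eta_1)$. Let $\omega$ consist of $A$, the potential off $A$, and the ratios $(\eta(z)-\eta_1)/S$ for $z\in A$. Given $\omega$, the variable $S$ has the Gamma$(|A|)$ law. If $A\ne\emptyset$, then $\la(B)$ is a strictly increasing function of $s=\log S$. With dots denoting derivatives in $s$,
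$$\dot\la=\sum\phi^2\dot\xi,\qquad\dot\xi=G'(\log\eta)(1-\eta_1/\eta)\mathbf 1_A.$$
If $A=\emptyset$, or in the limit $S\to0$, we have $\la(B)\le G(s_0/2)<\fa(\La/3)$. So $p$ is continuous in the range that we use, and $p(\fa(L))=e^{-L}$. Let $S_\omega(x)\le\infty$ be the value of $S$ at which $\la(B)$ reaches $x$.

Let $F(s)=\PP\{\log S>s\mid\omega\}$ and $k=-F'/F$. Integration by parts gives $k(s)=\E[S-|A|\mid\omega,\,S>e^s]$. Beyond $e^s$, the density of $S$ has logarithmic derivative at most $|A|e^{-s}-1$. Therefore
\begin{equation}\label{haz}
0\le k'/k=k-(e^s-|A|)\le\frac{e^s}{e^s-|A|}\qquad\text{if }e^s>|A|.
\end{equation}

To prove Proposition~\ref{gumbel} it suffices to find, on $[\fa(L),\fa(L+1)]$, an absolutely continuous function $\tilde p$ with
\begin{equation}\label{goal}
\tilde p=(1+O(e^{-\La^c}))p,\qquad-\tilde p'/\tilde p\sim\fd^{-1}(L/\La)^{1-\nu}.
\end{equation}

\subsection{Case (A)}

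\begin{lemma}\label{tight}
Let $\kappa=0$ and $\sum_B\eta\le21\La$. If $f$ is supported in $B$, $\|f\|=1$ and $\langle f,Hf\rangle\ge\fa(\La/3)$, then
$$\|\nabla f\|^2+\sum f^2|\xi-G(s_0)|\le Cb.$$
\end{lemma}

\begin{proof}
We have $(\xi-G(s_0))^+\le Cb(\eta e^{-s_0})^{1/2d}$. So \eqref{GN} gives $\sum f^2(\xi-G(s_0))^+\le Cb(\rho\|\nabla f\|)^{1/2}$. Since $\fa(\La/3)\ge G(s_0)-Cb$, the quantity to be estimated is at most $Cb(1+(\rho\|\nabla f\|)^{1/2})$. If $b\le1$, then $b=\rho^{-2}$ and this forces $\rho\|\nabla f\|\le C$. If $b>1$, then $\rho\|\nabla f\|\le C$ is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gumbel} in case (A)]
For $s=s_0+O(1)$ and all values of $\eta$,
\begin{equation}\label{speed}
|\dot\xi-G'(s)|\le o(b)+(\kappa+o(1))|\xi-G(s)|.
\end{equation}
Indeed, by Karamata's representation, $G'$ is asymptotic to a function whose logarithmic derivative tends to $\kappa$. This gives \eqref{speed} with $G'(\log\eta)$ in place of $\dot\xi$ when $\eta>\eta_1$. If $\log\eta\ge3s_0/4$, the factor $1-\eta_1/\eta$ is $1-o(1)$. Otherwise $G'(s)\le(\kappa+o(1))(G(s)-\xi)$, which covers the remaining cases.

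Let $x\in[\fa(L),\fa(L+1)]$, and consider a configuration with $\la(B)=x$ and $S\le20\La$. Note that $n\eta_1\le\La^{2/3}$. We claim that
$$\dot\la\sim b(L/\La)^\kappa.$$
For $\kappa=0$ this follows from \eqref{speed} with $s=s_0$ and Lemma~\ref{tight}. For $\kappa>0$ take $s=G^{-1}(x)$. Then $e^s\sim L$, because $\PP\{\xi(0)>x+2d\}\le p(x)\le n\PP\{\xi(0)>x\}$. The eigenvalue equation $(x+2d-\xi(z))\phi(z)=\sum_{y\sim z}\phi(y)$ gives $\sum\phi^2|\xi-x|\le4d=o(b)$. The claim follows from \eqref{speed}.

Every coordinatewise larger configuration has $\la(B)>x$, so $\exp(-\sum_B\eta)\le p(x)$. Thus $S_\omega(x)\ge L-\La^{2/3}$. The $\omega$ with $S_\omega(x)>L+\La^{2/3}$ contribute $o(e^{-L})$ to $p(x)$, by the tail of the Gamma law. For all other $\omega$ we have $k\sim L$ by \eqref{haz}. Put $\tilde p(x)=\PP\{\la(B)>x,\,S\le20\La\}$. Evaluating the integrand at $S=S_\omega(x)$, we obtain
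$$-\tilde p'(x)=\E\big[kF/\dot\la\,;\,S_\omega(x)\le20\La\big]\sim\frac{L\,p(x)}{b(L/\La)^\kappa}.$$
This is \eqref{goal}.
\end{proof}

\subsection{Case (B)}

\begin{lemma}[Convexity]\label{convex}
Let $w=\La^{1-2d\beta}$, $\zeta=C\La^{d\beta-1}$ with $C$ large, and $L\in[\La/2,2\La]$. On $[\fa(L-w),\fa(L+w)]$ there is a function $\tilde p=(1+O(e^{-\La^c}))p$ such that $\tilde p^{\,\zeta}$ is convex.
\end{lemma}

\begin{proof}
Let $x_0=\fa(L-w)$, $E=\{\la(B)>x_0\}$ and $n^*=2^d\La^{1+d\beta}\ge n$.

\emph{Step 1: $S-|A|$ is large.} Condition on $A$ and on the potential off $A$. Let $P_\theta$ be the law under which the variables $\eta-\eta_1$ on $A$ are exponential of rate $\theta\ge1$, so that $P_1$ is the conditional law. The event $E$ requires a defect. Conditioning increases the probability of $\{\xi(z)>x\}$ by a factor at most $e^{\eta_1}$, and $\eta_1=J(b)^{1/2}$. So the proof of \eqref{dense} gives $P_1(E)\le e^{-4c_0\La}$ for some $c_0>0$.

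Since $E$ is increasing, $P_\theta(E)\le P_1(E)^\theta$. This is the continuous form of a percolation inequality \cite[Theorem~2.38]{Gr}. To prove it, write an increasing $f\ge0$ of one variable as a mixture of indicators of half-lines. Minkowski's inequality gives $E_\theta f^\theta\le(E_1f)^\theta$, and one iterates over the coordinates. With $\theta=1+2c_0\La/n^*$ we get
$$P_1(E,\,S\le|A|+2c_0\La)\le P_1(E)^\theta\,\theta^{-|A|}e^{(\theta-1)(|A|+2c_0\La)}\le P_1(E)e^{-2c_0^2\La^2/n^*}.$$
Call $\omega$ \emph{good} if $S_\omega(x_0)\ge|A|+c_0\La$. For any other $\omega$, at least half of $\PP(E\mid\omega)$ comes from $S\le|A|+2c_0\La$, by the bound on the density preceding \eqref{haz}. These $\omega$ therefore contribute at most $2p(x_0)\exp(-c\La^{1-d\beta})$ to $p$. This is a fraction $O(e^{-\La^c})$ of $p$ on the whole interval, where $p\ge e^{-2w}p(x_0)$.

\emph{Step 2: the eigenvalue decelerates slowly.} We find $S^*_\omega\le\infty$ with $\PP\{S>S_\omega^*\}\le e^{-20\La}$ and
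\begin{equation}\label{dec}
\ddot\la\ge-C\La^\beta\dot\la\qquad\text{for }S_\omega(x_0)\le S<S^*_\omega.
\end{equation}
By the variational principle $\ddot\la\ge\sum\phi^2\ddot\xi$, and on $A$ we have $\ddot\xi\ge G''(\log\eta)(1-\eta_1/\eta)^2$. If $\gamma>0$, then $\ddot\xi\ge-C\dot\xi$ and we take $S_\omega^*=\infty$.

If $\gamma=0$, then $\ddot\xi\ge-C\eta\dot\xi$, $\log G'(\log\eta)\asymp-\eta$ and $\La\asymp\rho^d\log\rho$. Let $S_\omega^*$ be the value of $S$ beyond which more than $c_1\rho^d$ sites of $B$ have $\eta>\La^{\beta/2}$. A union bound gives the required probability. In the range of \eqref{dec} we have $\|\nabla\phi\|^2+\sum\phi^2|\xi|\le Cb$. By \eqref{GN}, the sites with $\eta>\La^{\beta/2}$ have $\phi^2$-mass at most $1/4$ if $c_1$ is small. Those with $\eta<2\eta_1$ have mass $o(1)$, since $|\xi|\gg b$ there. Hence $\dot\la\ge\exp(-C\La^{\beta/2})$. The sites with $\eta>\La^\beta$ contribute at most $\exp(-c\La^\beta)$ to $\sum\phi^2\eta\dot\xi$, and \eqref{dec} follows.

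\emph{Step 3: mixing.} Put $F_\omega(x)=F(\log S_\omega(x))$ and $F^*_\omega=F(\log S^*_\omega)$. The derivative of $F_\omega^\zeta$ in $x$ is $-\zeta F^\zeta k/\dot\la$. For good $\omega$, in the range of \eqref{dec}, the bound \eqref{haz} gives
$$\frac{\dd}{\dd s}\log\frac{F^\zeta k}{\dot\la}\le-\zeta c_0\La+1+\frac{n^*}{c_0\La}+C\La^\beta\le0.$$
So $f_\omega=(F_\omega^\zeta-(F_\omega^*)^\zeta)^+$ is convex on $[x_0,\infty)$. Define $\tilde p=\E[f_\omega^{1/\zeta};\,\omega\text{ good}]$. Then $\tilde p^{\,\zeta}$ is convex by Minkowski's inequality. Finally,
$$0\le F_\omega-f_\omega^{1/\zeta}\le\zeta^{-1}F_\omega^{1-\zeta}(F^*_\omega)^\zeta.$$
By H\"older's inequality the mean of the right side is at most $\zeta^{-1}p\,(e^{-20\La}/p)^\zeta=O(e^{-\La^c})p$.
\end{proof}

The next proof is a quantitative version of the coarse graining familiar from Lifshitz tails.

\begin{lemma}[Dilation]\label{dil}
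Let $L,L'\in[\La/3,3\La]$, $y=-\fa(L)$ and $y'=-\fa(L')$. Then
$$\log(L'/L)=(\gamma+d/2+o(1))\log(y/y')+O(\iota^{1/2}).$$
\end{lemma}

\begin{proof}
By symmetry it suffices to show
\begin{equation}\label{dilgoal}
L'\le(y/y')^{\gamma+d/2+o(1)}L+C\iota^{1/2}\La.
\end{equation}
Put $W=-\xi$, $\tau=\rho^{-7/4}$ and $m=\lceil\rho^{1/2}\rceil$. Recall that $y,y'\asymp\rho^{-2}$, $n\le\rho^d/\iota$ and $\rho^{-1/4}=\iota^{\gamma+6}$.

\emph{Step 1: a rate function.} For $w\le\tau$ let $\II(w)$ be the infimum of the relative entropy, with respect to the law of $W(0)$, of the laws on $[0,\tau]$ with mean at most $w$. The function $\II$ is convex, and conditioning on $W<w$ shows $\II\le J$. For $\epsilon\in(0,1)$ we have $\E[e^{(1-\epsilon)J(W)};W\le\tau]\le1/\epsilon$. The entropy inequality and the convexity of $J$ then give $\II\ge(1-\epsilon)J-\log(1/\epsilon)$. Thus $\II\sim J$ uniformly. By convexity, $w\II'(w)/\II(w)\to-\gamma$ uniformly for $w\le\tau/2$, so
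\begin{equation}\label{RV}
\II(w')=\II(w)(w/w')^{\gamma+o(1)}\qquad\text{for }w,w'\le\tau/2.
\end{equation}

\emph{Step 2: coarse graining.} Cover $B$ and one surrounding layer by blocks of side $m$, indexed by $j\in\Z^d$. Let $w_j$ be the block mean of $W\wedge\tau$, rounded up to a positive multiple of $\iota y$. There are at most $\rho^{Cn/m^d}\le e^{\iota\La}$ possible arrays $(w_j)$. Fix one that occurs together with $\{\la(B)>-y\}$ with probability at least $e^{-L-\iota\La}$.

Call $j$ \emph{clean} if $w_j\le\iota\tau$. A clean block contains $k=\lceil(1-\iota)m^d\rceil$ sites at which $W\le\tau$ and whose mean is at most $w_j/(1-\iota)$. By Chernoff's bound and \eqref{RV}, this has probability at most
$$\binom{m^d}ke^{-k\II(w_j/(1-\iota))}\le e^{-(1-\iota^{1/2})m^d\II(w_j)}.$$
By independence,
\begin{equation}\label{budget}
m^d\sum_{j\text{ clean}}\II(w_j)\le L+C\iota^{1/2}\La.
\end{equation}

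Fix a configuration with this array and $\la(B)>-y$, and let $\phi$ be its eigenfunction. Let $\bar\phi$ be the function of block means of $\phi$, and write $\bar\phi=m^{-d/2}f_j$ on block $j$. The inequalities of Jensen and Poincar\'e give $\|\nabla f\|^2\le m^2\|\nabla\phi\|^2\le C/\rho$ and $\|\phi-\bar\phi\|^2\le C/\rho$. Since $\tau/\rho\le\iota^2y$, the triangle inequality in $\ell^2(W\wedge\tau)$ yields
\begin{equation}\label{energy}
m^{-2}\|\nabla f\|^2+\sum w_jf_j^2\le(1+C\iota)y.
\end{equation}
Put $f_*=\iota(m^d/n)^{1/2}$ and $\hat f=(f-f_*)^+$. Then $\|\hat f\|\ge1-C\iota$, and \eqref{energy} also holds for $\hat f$.

Let $\mathcal J$ be the set of indices within sup-distance one of the support of $\hat f$. If $j\in\mathcal J$ is not clean, then either $w_jf_j^2\ge\iota\tau f_*^2/4$, or $f$ varies by $f_*/2$ next to $j$. By \eqref{energy}, such blocks have total volume at most
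\begin{equation}\label{unclean}
Cm^df_*^{-2}\big(y/(\iota\tau)+1/\rho\big)\le C\rho^{d-1/4}\iota^{-4}.
\end{equation}

\emph{Step 3: the dilated island.} Take new blocks of integer side $m'=\sigma m$, where $\sigma\asymp1$. For $j\in\mathcal J$ put $w_j'=\sigma^{-2}w_j$ if $j$ is clean, and $w'_j=\sigma^{-2}\iota y$ otherwise. Let $E_j$ be the event that, on the new block $j$, we have $W\le\tau$ everywhere and the mean of $W$ is at most $(1+\iota)w_j'$.

Under the product of near-minimisers in the definition of $\II(w_j')$, Chebyshev's inequality shows that $E_j$ fails with probability at most $\tau/(\iota^2w_j'm'^d)\le\iota$. The entropy inequality gives $-\log\PP(E_j)\le(1+C\iota)m'^d\II(w_j')$. For blocks that are not clean use $\II(w_j')\le C\iota^{-\gamma-1}J(b)$. Then \eqref{RV}, \eqref{budget} and \eqref{unclean} give
\begin{equation}\label{price}
-\log\PP\Big(\bigcap_{j\in\mathcal J}E_j\Big)\le\sigma^{d+2\gamma+o(1)}L+C\iota^{1/2}\La.
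\end{equation}

Let $\bar\psi$ equal $m'^{-d/2}\hat f_j$ on the new block $j$, and let $\psi$ be the average of its translates by $\{0,\dots,m'-1\}^d$. Then $\psi$ is supported on the blocks in $\mathcal J$. By Jensen's inequality, $\|\nabla\psi\|^2\le m'^{-2}\|\nabla\hat f\|^2$ and $\|\psi-\bar\psi\|^2\le C/\rho$. On $\bigcap E_j$ we therefore get from \eqref{energy}
$$\|\nabla\psi\|^2+\sum W\psi^2\le(1+C\iota)\sigma^{-2}y\,\|\psi\|^2.$$
Choose $m'$ so that $(1+C\iota)\sigma^{-2}y\in[(1-2\iota)y',(1-\iota)y']$. On $\bigcap E_j$, a fixed cube of volume $Cn$ now has eigenvalue at least $-(1-\iota)y'$. By Lemma~\ref{rough}(b) this has probability at most $Cn\,p(-y')+e^{-20\La}$. Comparison with \eqref{price} proves \eqref{dilgoal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gumbel} in case (B)]
Lemma~\ref{rough}(a) gives $\fd\asymp b/\La$. Take $w$, $\zeta$ and $\tilde p$ from Lemma~\ref{convex}. Since $w/\La\gg\iota^{1/2}$, Lemma~\ref{dil} shows that the intervals $[\fa(L-w),\fa(L)]$ and $[\fa(L+1),\fa(L+w)]$ both have length $(1+o(1))w\fd(L/\La)^{\nu-1}$. Since $\zeta w\to0$, the function $\tilde p^{\,\zeta}$ drops by $(1+o(1))\zeta we^{-\zeta L}$ over each of them. By convexity, its derivative on $[\fa(L),\fa(L+1)]$ lies between the two chord slopes. This is \eqref{goal}.
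\end{proof}

\subsection{Larger cubes}

\begin{lemma}\label{large}
Let $Q$ be a cube of side $\ell$. Uniformly in $x\in[\fa(0.6\La),\fa(1.5\La)]$ and $w\ge1/\ell$,
$$\PP\{\la(Q)>x\}\sim\ell^dp(x)/n,\qquad\PP\{x\le\la(Q)\le x+w\}\le\La^Cw\,\PP\{\la(Q)>x\}.$$
\end{lemma}

\begin{proof}
The lower bound on the tail follows from disjoint translates of $B$ in $Q$. The set $D'$ of Lemma~\ref{rough}(b) lies in a single cell for a fraction $1-o(1)$ of the shifted tilings by $B$. Averaging over the shifts bounds the tail by $(1+o(1))\ell^dp(x-2e^{-\La^c})/n$, and Proposition~\ref{gumbel} applies. Finally, $D'$ lies in a translate $B'\subset Q$ of $B$, so $\la(Q)-e^{-\La^c}\le\la(B')\le\la(Q)$. A union bound over $B'$ and Proposition~\ref{gumbel} give the second claim.
\end{proof}

\section{Reduction to a variational problem}\label{red}

We consider times $t\in[T,T\La^4]$, where from now on $\La=d\log T$. A statement holds \emph{typically} if it holds on an event of probability $1-O(\La^{-2})$ whenever $T$ exceeds some almost surely finite $T_0$. It then holds with probability tending to one. It also holds almost surely for all large $i$ along any deterministic sequence $T_i\ge e^i$.

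\subsection{Islands}

Let $\chi=\log\fa(\La)$ if $\xi$ is unbounded and $\chi=1$ otherwise. Put
$$r=T\fd/\chi,\qquad a=\fa(\log(r^d/n)),\qquad a_-=a-\fd N^2,\qquad\delta=e^{-N^3}.$$
Divide $\Z^d$ into \emph{tiles} $Q$ of side $\ell$, and fix a corner $z_Q$ of each. Let $\BB$ be a cube of tiles around the origin, of side about $2T\La^K$, where $K$ is a large constant. Put $x_Q=z_Q/r$ and $Y_Q=(\la(Q)-a)/\fd$. The $Y_Q$ are i.i.d. By Proposition~\ref{gumbel} and Lemma~\ref{large}, $\bar F(y)=(r/\ell)^d\,\PP\{Y_Q>y\}$ satisfies
\begin{equation}\label{Fbar}
\bar F(0)\to1,\qquad\bar F(y+w)=(1+o(1))e^{-(1+o(1))w}\bar F(y)\quad\text{for }|y|,|y+w|\le2N^2.
\end{equation}

The tiles in $\BB$ with $\la(Q)>a_-$ are the \emph{islands}. Order them as $Q_1,\dots,Q_m$, with decreasing eigenvalues $\la_1,\dots,\la_m$, and put $\la_{m+1}=a_-$. Condition on the set of islands and on the potential outside them. Then the eigenvalues of the island tiles are i.i.d., and by Lemma~\ref{large}
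\begin{equation}\label{weg}
\text{each falls in a given subinterval of $[a_-,a+\fd N^2]$ of length $w\ge\delta$ with probability}\le\La^Cw.
\end{equation}

The following hold typically.
\begin{itemize}
\item[(T1)] $m\le e^{2N^2}$, and $\la_k-\la_{k+1}\ge\delta$ for all $k\le m$. All $Y_Q$ in $\BB$ are at most $CN$, and some tile with $|x_Q|\le1$ has $Y_Q\ge-N$.
\item[(T2)] If $D\subset\BB$ lies in a cube of side $\lceil\sqrt\ell\,\rceil$ and $\la(D)>a_-$, then $D$ lies in one tile, at distance at least $\sqrt\ell$ from its complement.
\item[(T3)] No tile in $\BB$ contains two disjoint sets with eigenvalues above $\fa(2\La/3)$.
\item[(T4)] $1-\La^2\le\xi\le\La^C$ on $\BB$. In case (A), $\sum\eta\le21\La$ on every translate of $B$ in $\BB$.
\end{itemize}
Indeed, (T1) follows from \eqref{Fbar} and \eqref{weg}, and (T4) is a union bound. If (T2) fails, then Lemma~\ref{rough}(b) gives a translate of $B$ with eigenvalue above $a_--\fd$, within distance $C\sqrt\ell$ of the boundary of a tile. This has probability at most $C|\BB|\ell^{-1/2}p(a_--\fd)\le e^{2N^2}\ell^{-1/2}$. For (T3), the van den Berg--Kesten inequality~\cite{vdBK} states that two increasing events occur disjointly with probability at most the product of their probabilities; it applies here by discretisation. So (T3) fails with probability at most $|\BB|\,\PP\{\la(Q)>\fa(2\La/3)\}^2=e^{-\La/3+o(\La)}$.

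For $1\le k\le m+1$ let $H_k$ be the operator on $\BB$ obtained by replacing $\xi$ with $-\La^2$ on $Q_1,\dots,Q_{k-1}$. Denote its principal eigenvalue by $\hat\la_k$, its normalised positive eigenfunction by $\phi_k$, and its Green function by $\GG^k_\la$. Put $\psi_k=\phi_k/\|\phi_k\|_1$.

\begin{lemma}\label{island}
Typically $\hat\la_{m+1}\le a_-+C/\ell$, and the following hold for all $k\le m$.
\begin{itemize}
\item[(a)] $\la_k\le\hat\la_k\le\la_k+C/\ell$, and the second eigenvalue of $H_k$ is at most $\la_k-\delta/2$.
\item[(b)] $\psi_k$ has mass at most $\exp(-\ell^{1/5})$ outside $Q_k$. There is $Z_k\in Q_k$ such that, for each $\eps>0$, the mass outside the ball of radius $K_\eps b^{-1/2}$ around $Z_k$ is at most $\eps$. Here $K_\eps$ is deterministic.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $H_k$ has eigenvalue $x>\la_{k+1}+C/\ell$ on a set $D$. By Lemma~\ref{det}(a) and (T2), there is a subset of $D$ inside one island with eigenvalue at least $x-C/\ell$. This island must be $Q_k$, and the subset is at distance $\sqrt\ell$ from its complement. This argument gives the bounds on $\hat\la_k$ and on $\hat\la_{m+1}$. With Lemma~\ref{det}(c) and (T3) it also gives the bound on the second eigenvalue.

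By Proposition~\ref{gumbel}, $a_--\fa(2\La/3)\asymp b$. Apply Lemma~\ref{det}(a) again, to the subset found for $D=\BB$. We obtain a set $S_k$, deep inside $Q_k$ and contained in a cube of side $\lceil Cb^{-1/2}\rceil$, with $\la(S_k)>\fa(2\La/3)$. Pick $Z_k\in S_k$. By (T3), $\la(Q_k\setminus S_k)\le\hat\la_k-cb$. By the first paragraph, $H_k$ has eigenvalue at most $\la_k-\delta/2$ on $\BB\setminus S_k$.

Lemma~\ref{det}(b) with $D'=\BB\setminus S_k$ shows that $\phi_k$ has $\ell^1$-mass at most $\exp(-\ell^{1/5})$ at distance more than $\ell^{1/4}$ from $S_k$. Within that distance use the lemma with $D'=Q_k\setminus S_k$ and the Cauchy--Schwarz inequality. The $\ell^1$-mass at distance between $M\rho$ and $\ell^{1/4}$ from $S_k$ is at most $C\rho^{d/2}e^{-cM}$ for $M\ge1$. If $b$ is large, then $S_k=\{Z_k\}$ and the mass off $Z_k$ is at most $Cb^{-1/2}+\exp(-\ell^{1/5})$.

It remains to check that $\|\phi_k\|_1\ge c\rho^{d/2}$. This is trivial if $\rho=1$. In case (B) it follows from \eqref{GN} and $\|\nabla\phi_k\|^2\le-\hat\la_k\le Cb$. Otherwise $\kappa=0$. Let $f$ be the normalised restriction of $\phi_k$ to the translate of $B$ centred at $Z_k$. By \eqref{IMS} and the decay just proved, $\langle f,Hf\rangle\ge\hat\la_k-e^{-\La^c}$. Lemma~\ref{tight} and \eqref{GN} then give $\|f\|_1\ge c\rho^{d/2}$.
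\end{proof}

\subsection{The cost of reaching an island}

Define
$$\Gamma(Q,\la)=-\log\GG^{m+1}_\la(0,z_Q).$$
This is increasing and concave in $\la$, because the Green function is a Laplace transform. It is determined by the set of islands and the potential outside them.

For $\la\le\La^C$, the equation for the Green function shows that its values at neighbouring sites differ by a factor at most $\La^C$. The strong Markov property gives $\GG(0,x)\GG(x,z)\le\GG(x,x)\GG(0,z)$. Put $W_j=H_j-H_{j+1}$, which is supported on $Q_j$ and satisfies $1\le W_j\le\La^C$ there. The resolvent identity
$$\GG^j=\GG^{j+1}+\GG^{j+1}(W_j+W_j\GG^jW_j)\GG^{j+1}$$
now gives $\GG^j_\la(0,z)\le e^{C\ell N}\GG^{j+1}_\la(0,z)$ if $\la\ge\hat\la_j+\delta/4$. Iterating, we find that typically
\begin{equation}\label{comp}
\GG^{m+1}_\la(0,z)\le\GG^k_\la(0,z)\le e^{\ell^2}\GG_\la^{m+1}(0,z)\qquad\text{for }\hat\la_k+\delta/4\le\la\le\La^C.
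\end{equation}

For a potential $V\le0$ let $e_V(x,y)$ be the expectation of $\exp\int_0^{\tau_y}V$ on $\{\tau_y<\infty\}$. Here the walk has generator $\Delta$, starts at $x$, and first hits $y$ at time $\tau_y$. Then $e_V(x,y)e_V(y,z)\le e_V(x,z)$. If $\xi$ is bounded, we use Zerner's shape theorem~\cite{Z}, for the discrete-time potential $\log(1-\xi/2d)$. It provides a deterministic norm $\alpha$ such that, almost surely,
\begin{equation}\label{shape}
-\log e_\xi(0,z)=\alpha(z)+o(|z|)\qquad\text{as }|z|\to\infty.
\end{equation}
If $\xi$ is unbounded we put $\alpha=|\cdot|$.

\begin{lemma}\label{cost}
Fix $\epsilon>0$. Typically, for all tiles $Q\subset\BB$ and all $\la\in[a_-+\fd,a+\fd N^2]$,
$$\frac{\Gamma(Q,\la)}{T\fd}\ge(1-\epsilon)\alpha(x_Q)-o(1),\qquad\text{and}\qquad\frac{\Gamma(Q,\la)}{T\fd}\le(1+\epsilon)\alpha(x_Q)+o(1)\ \text{ if }|x_Q|\le\La^6.$$
\end{lemma}

\begin{proof}
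Recall that $T\fd=r\chi$, so errors $O(\sqrt T)$ in $\Gamma$ are harmless. Write $z=z_Q$.

\emph{Upper bound.} If $\xi$ is unbounded, keep a single shortest path from $0$ to $z$. Each site on it costs $\log(\la+2d-\xi)\le(1+o(1))\chi+\log(1+\xi^-)$. By Markov's inequality the last terms typically sum to $O(|z|+\La)$, simultaneously for all $z$. Crossing the islands adds $O(m\ell N)$.

If $\xi$ is bounded, then $\la<0$, and $\hat\la_1\le\fa(2\La)-cb\le-cb$. By \eqref{comp},
$$\GG_\la^{m+1}(0,z)\ge e^{-\ell^2}\GG^1_0(0,z)\ge ce^{-\ell^2}\Big(e_\xi(0,z)-\sum_{x\in\partial\BB}e_\xi(0,x)\Big),$$
where $\partial\BB$ is the outer boundary. Now apply \eqref{shape}; the sum is negligible if $K$ is large.

\emph{Lower bound.} We first show that sparse obstructions do not matter. Let $\GG$ be a Green function. Mark the cubes of a tiling of side $k$ independently, each with probability at most $q$, and let $D$ be the unmarked region. Suppose that, for some $V\le0$ and $M\ge2k$, and for $x,y$ in the domain,
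\begin{itemize}
\item[(i)] $\GG(x,y)\le M$ whenever $y$ is adjacent to $D$;
\item[(ii)] the Green function restricted to $D$ is at most $Me_V(x,y)^{1-\epsilon}e^{-|x-y|/M}$;
\item[(iii)] $e_V(x,y)\ge1/M$ whenever $|x-y|\le4dk$.
\end{itemize}
We claim that
\begin{equation}\label{sparse}
\GG(0,z)\le M^C\,\Sigma\,\big(1+\sup_x\GG(x,z)\big)\,e_V(0,z)^{1-\epsilon},
\end{equation}
where $\Sigma$ depends only on the marks, and $\E\Sigma\le2$ provided that $qM^C\le1/2$.

To see this, expand $\GG(0,z)$ as a sum over paths. Cut a path at its first entrance to a marked cube, at its last exit from that cube, at its next entrance to a marked cube, and so on. This gives \emph{distinct} marked cubes, with reference sites $w_1,\dots,w_j$. Put $w_0=0$ and $w_{j+1}=z$. The $j+1$ stretches before, between and after these cubes lie in $D$ or are empty. By (ii) and (iii), stretch $i$ has weight at most $M^Ce_V(w_i,w_{i+1})^{1-\epsilon}e^{-|w_i-w_{i+1}|/M}$, summed over its endpoints. After deleting the nonempty stretches, each remaining connected piece ends next to $D$ or at $z$, so its weight is at most $M$ or $\sup_x\GG(x,z)$. Supermultiplicativity of $e_V$ gives \eqref{sparse} with
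$$\Sigma=\sum_{j\ge0}M^{Cj}\sum_{w_1,\dots,w_j}\prod_{i=1}^je^{-|w_i-w_{i-1}|/M}.$$
The bound on $\E\Sigma$ follows from the independence of distinct marks.

We apply \eqref{sparse} to $\GG=\GG^{m+1}_\la$, which is at most $2/\fd$ everywhere. Typically $\Sigma\le T$.

In case (B), mark the dense cubes of side $k=\lceil\rho^{1/2}\rceil$ and take $V=\xi$ and $M=e^{Ck}$. H\"older's inequality gives $\GG^D_\la\le(\GG_0^D)^{1-\epsilon}(\GG^D_{\la/\epsilon})^\epsilon$. Since $|\la|\le C\rho^{-2}$ and $\la(D)\le-c/\rho$, condition (ii) follows from \eqref{CT} and $\GG^D_0(x,y)\le e_\xi(x,y)\GG_0^D(y,y)$. Also $qM^C\to0$ by \eqref{dense}. We conclude by \eqref{shape}.

In case (A), mark the sites with $\xi>a_-$ and take $V=(\xi-a_-)\wedge0$ and $M=\La^C$. Then $q\le\exp(-\La^{1/2})$ by Lemma~\ref{rough}(a). Condition (ii) follows by interpolating $\GG^D_\la\le e_V/\fd$ with \eqref{CT}. It remains to estimate $e_V(0,z)$.

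Suppose first that $\xi$ is unbounded. The walk visits at least $|z|$ distinct sites before it hits $z$, so
$$\E e_V(0,z)\le\Big(\E\frac{2d}{2d-V(0)}\Big)^{|z|}\le(C/a_-)^{|z|}.$$
Markov's inequality finishes the proof, as $\log a_-\sim\chi$.

Now let $\xi$ be bounded, so that $a_-\to0$. Fix a large constant $k$, and put $y=c\epsilon k^{-2}$ with $c$ small. For large $T$ we have $V\le V'=(\xi+y)\wedge0$. Apply \eqref{sparse} once more, to the Green function of $\Delta+V'$ on $\Z^d$, with dense $k$-cubes marked, reference potential $\xi$ and $M=e^{Ck}$. Condition (ii) holds as in case (B). Condition (i) holds because an unmarked cube contains a site with $V'\le-k^{-2}/2$, so that $\GG(x,x')\le\GG(x',x')\le Ck^2$ for $x'$ adjacent to it. Dividing by $\GG(z,z)\ge c$ gives $e_{V'}(0,z)\le C\Sigma\,e_\xi(0,z)^{1-\epsilon}$, where now $\Sigma$ is finite and independent of $T$. We conclude by \eqref{shape}.
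\end{proof}

\subsection{The solution profile}

Define
$$\Psi_k(t)=\la_k-\Gamma(Q_k,\la_k)/t,$$
and call the island $Q_k$ \emph{leading} at time $t$ if $\Psi_k(t)\ge\max_j\Psi_j(t)-\delta$. By (T1) and Lemma~\ref{cost}, typically
\begin{equation}\label{best}
\max_j\Psi_j(t)\ge a-2\fd N\qquad\text{for all }t\ge T.
\end{equation}
If $\hat\la_{m+1}\le a_-+\delta/2$, then $\Gamma(Q,\la)\ge-2N^3$ for $\la\ge a_-+\delta$. In particular, islands with $\la_k<a_-+\fd$ are never leading. Under the same condition, for $\la\in[a_-+\delta,a+C\fd N]$,
\begin{equation}\label{slope}
\la-\Gamma(Q,\la)/t\ge a-3\fd N\quad\text{implies}\quad\partial_\la\Gamma(Q,\cdot)\le t/4\ \text{ on }[\la-\delta,\infty).
\end{equation}
Indeed, the hypothesis gives $\Gamma(Q,\la)\le Ct\fd N$ and $\la-\delta\ge a_-+\fd N^2/2$. By concavity the derivative is at most $Ct/N$.

\begin{prop}\label{profile}
Typically, the following hold for all $t\in[T,T\La^4]$.
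\begin{itemize}
\item[(a)] At most two islands are leading.
\item[(b)] $v(t)$ is within $\ell^1$-distance $1/T$ of a convex combination of the $\psi_k$ of the leading islands.
\item[(c)] $t^{-1}\log U(t)=\max_k\Psi_k(t)+O(1/\ell)$.
\end{itemize}
For each fixed $t$ in this range, only one island is leading with probability $1-o(1)$, uniformly in $t$.
\end{prop}

\begin{proof}
(a) Cover the time range by a geometric grid of ratio $1+\delta$, with at most $CN/\delta$ points. If three islands are leading at some time, then at a neighbouring grid time their values of $\Psi$ exceed $a-3\fd N$ and differ by at most $\La^C\delta$. Condition on the set of islands and the potential outside them, assuming $m\le e^{2N^2}$ and $\hat\la_{m+1}\le a_-+\delta/2$. Fix a grid time, three island tiles and the eigenvalue of the first. By \eqref{slope}, each of the other two eigenvalues must lie in a given interval of length $\La^C\delta$. By \eqref{weg} and a union bound, the total probability is at most $m^3\delta^{-1}\La^C\delta^2=O(\La^{-2})$. The same argument for two islands at a fixed time gives the last statement of the proposition.

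(b) and (c). Almost surely $\max_{|z|\le j}\xi(z)\le(\log j)^C$ for large $j$. In the Feynman--Kac formula, paths leaving $\BB$ therefore contribute at most
$$\sum_{j\ge T\La^K/2}e^{t(\log j)^C}(2det/j)^j\le e^{-T\La^K/2}$$
if $K$ is large. The remaining part of the solution is $e^{tH_{m+1}}\delta_0+\sum_{k\le m}u_k$, where
$$u_k=(e^{tH_k}-e^{tH_{k+1}})\delta_0=e^{t\hat\la_k}\int_0^te^{(t-s)(H_k-\hat\la_k)}g_k(s)\,\dd s,\qquad g_k(s)=e^{-s\hat\la_k}W_ke^{sH_{k+1}}\delta_0\ge0.$$
The first term has mass at most $|\BB|^{1/2}e^{t(a_-+C/\ell)}$. By \eqref{comp} and the bound for neighbouring sites,
$$M_k:=\int_0^\infty\|g_k(s)\|_1\dd s=\|W_k\GG^{k+1}_{\hat\la_k}\delta_0\|_1=\exp\{-\Gamma(Q_k,\hat\la_k)+O(\ell^2)\}.$$
Since $\|u_k\|_1\le|\BB|^{1/2}e^{t\hat\la_k}M_k$ and $\Gamma$ is increasing, every island satisfies
\begin{equation}\label{upper}
\log\|u_k\|_1\le t\Psi_k(t)+Ct/\ell.
\end{equation}

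Now let $Q_k$ be leading. By \eqref{best}, \eqref{slope} and \eqref{comp},
$$\int_{t/2}^\infty\|g_k(s)\|_1\dd s\le e^{-t\delta/8}\|W_k\GG^{k+1}_{\hat\la_k-\delta/4}\delta_0\|_1\le e^{-t\delta/16+O(\ell^2)}M_k.$$
For $s\le t/2$, the spectral gap from Lemma~\ref{island}(a) gives
$$\big\|e^{(t-s)(H_k-\hat\la_k)}g_k(s)-\langle\phi_k,g_k(s)\rangle\phi_k\big\|_1\le|\BB|^{1/2}e^{-t\delta/4}\|g_k(s)\|_1.$$
Moreover $\phi_k\ge e^{-\ell^2}$ on $Q_k$, by Lemma~\ref{island}(b) and the eigenvalue equation. So $\langle\phi_k,g_k(s)\rangle\ge e^{-\ell^2}\|g_k(s)\|_1$. Since $\ell^2+\log|\BB|=T^{o(1)}$, these estimates and \eqref{slope} give
$$\big\|u_k/\|u_k\|_1-\psi_k\big\|_1\le e^{-t\delta/20},\qquad\log\|u_k\|_1=t\Psi_k(t)+O(t/\ell).$$
As $1/\ell\ll\delta$, it follows from \eqref{best} and \eqref{upper} that all other terms together carry a fraction at most $e^{-t\delta/2}$ of the mass.
\end{proof}

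\section{Ageing: a weak limit theorem}\label{secweak}

\begin{proof}[Proof of Theorem~\ref{cities}]
For $t\in[e^i,e^{i+1})$ take $T=e^i$. Let $Z_t^1$ and $Z_t^2$ be the sites $Z_k$ of the two islands with the largest values of $\Psi_k(t)$. By regular variation $b_t\asymp b$. Now combine Proposition~\ref{profile} with Lemma~\ref{island}(b).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{weak} and~\ref{scaling}]
By independence and \eqref{Fbar}, the points $(x_Q,Y_Q)$ converge in law to $\Pi$. For fixed $c,C>0$, the expected number of tiles in $\BB$ with $|x_Q|>M$ and $Y_Q>c|x_Q|-C$ tends to zero as first $T$ and then $M$ tend to infinity. Lemma~\ref{cost} gives
$$\frac{\Psi_k(\theta T)-a}{\fd}=Y_{Q_k}-\frac{\alpha(x_{Q_k})}\theta+o(1)$$
in probability, uniformly over islands with bounded $(x_Q,Y_Q)$. Its lower bound on $\Gamma$ rules out all other islands. For each $\theta$, the maximiser of $y-\alpha(x)/\theta$ over $\Pi$ is almost surely unique. Hence, at any finite set of times $\theta T$ with $\theta\ge1$, the rescaled leading islands converge jointly to these maximisers.

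By Proposition~\ref{profile}(b) and Lemma~\ref{island}(b), $X_t$ lies in a leading island. Together with Proposition~\ref{profile}(c) this proves Theorem~\ref{scaling}, with $a_T=a$, $\fd_T=\fd$ and $r_T=r$.

With probability tending to one, there is a unique leading island at time $T$ and at time $(1+\theta)T$. If the two differ, the profiles at these times have distance $2-o(1)$. If they agree, this island is the only leading one at all intermediate times, because $\Psi_k-\Psi_j$ is affine in $1/t$. The profile then moves by at most $2/T$. So both limits in Theorem~\ref{weak} equal $\PP\{x_1=x_{1+\theta}\}$.

The image of $\Pi$ under $(x,y)\mapsto(\alpha(x),y)$ has intensity $c_\alpha s^{d-1}\dd s\,e^{-y}\dd y$. A point $(s,y)$ wins at both times if there is no point $(s',y')$ with
$$y'>y+\min\{s'-s,\ (s'-s)/(1+\theta)\}.$$
This region has measure $c_\alpha e^{-y}D(s)$, where $D(s)$ is the bracket in the formula for $I(\theta)$, evaluated at $s$. By the Mecke formula,
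$$\PP\{x_1=x_{1+\theta}\}=\int_0^\infty\!\!\int_\R c_\alpha s^{d-1}e^{-y}\exp\{-c_\alpha e^{-y}D(s)\}\,\dd y\,\dd s=I(\theta).$$
Clearly $I$ is positive and strictly decreasing, with $I(0)=1$.
\end{proof}

\section{Ageing: an almost-sure limit theorem}\label{secstrong}

Throughout this section we use Lemma~\ref{cost} with $\epsilon=1/10$.

\begin{proof}[Proof of the first part of Theorem~\ref{strong}]
Suppose the integral converges, so that $h\to\infty$. Replacing $h$ by $h\wedge(\log t)^2$ preserves convergence. Fix $c_0>0$, and let $T=e^i$ and $\vartheta=c_0h(T)$.

Suppose $R_\eps(t)>c_0th(t)$ for some $t\in[T,eT]$. Then $\|v(t)-v(\vartheta T)\|_1\le\eps<2$. By Proposition~\ref{profile}(b) and Lemma~\ref{island}(b), typically some island $Q$ is leading at both times. As it is leading at time $t$, Lemma~\ref{cost}, (T1) and \eqref{best} give
$$|x_Q|\le CN,\qquad-3N\le Y_Q\le CN.$$
As it is leading at time $\vartheta T$, Lemma~\ref{cost} gives $Y_{Q'}\le Y_Q+C$ for all tiles with $|x_{Q'}|\le\vartheta$.

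There are $M\asymp(\vartheta r/\ell)^d$ such tiles $Q'$. Given $Y_Q=y\in[-3N,CN]$, each of them exceeds $y+C$ with probability at least $c\,\PP\{Y_{Q'}\ge y\}$, by \eqref{Fbar}. So a given tile $Q$ has the stated properties with probability at most $\int_0^1e^{-cMs}\dd s\le C/M$. Summing over the $O((Nr/\ell)^d)$ possible tiles gives
$$C(N/\vartheta)^d\le C\big(\log i/h(e^i)\big)^d.$$
This is summable in $i$. The Borel--Cantelli lemma shows that the upper limit is at most $c_0$, and $c_0$ was arbitrary.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{strong}]
We may replace $h$ by $h\vee(\log t)^{1/d}$. Indeed, if $h(t)\le(\log t)^{1/d}$ for arbitrarily large $t$, then each interval $[\sqrt t,t]$ contributes at least $c(\log\log t)^d$ to the new integral, so it still diverges.

Fix $M>1$. Let $T_{i+1}=T_i\La_i^{K'}$, where $\La_i=d\log T_i$ and $K'$ is a large constant. Put $N_i=\log\La_i$ and $\vartheta_i=Mh(T_{i+1})$. Since $h$ is monotone and $\log(T_{i+2}/T_{i+1})\asymp N_i$,
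\begin{equation}\label{div}
\sum_iN_i(N_i/\vartheta_i)^d=\infty.
\end{equation}
The terms with $\vartheta_i>\La_i^3$ have a finite sum, and we discard them. Fix a remaining $i$ and drop it from the notation, so that $\La^{1/2d}\le\vartheta\le\La^3$.

For integers $1\le j\le N/4d$ choose $y_j$ with $\bar F(y_j)\asymp(e^j\vartheta)^{-d}$. By \eqref{Fbar}, $y_j\sim d(j+\log\vartheta)$. Since $e^j\le\vartheta^{1/2}$, we have $y_j\ge N/3$ and $y_j>y_{j'}/2$ for all $j,j'$. Let $E_j$ be the event that some tile $Q$ satisfies
$$e^{j-1}<10\alpha(x_Q)/N\le e^j,\qquad Y_Q>y_j+1,$$
while every other tile $Q'\subset\BB$ with $\alpha(x_{Q'})\ge\La^{-2}$ satisfies
$$Y_{Q'}\le\begin{cases}y_j/2&\text{if }\alpha(x_{Q'})\le e^jN,\\ y_j+\alpha(x_{Q'})/(4e^j\vartheta)&\text{otherwise.}\end{cases}$$

\emph{Step 1: $E_j$ forces a long lifetime.} Typically the tiles with $\alpha(x_{Q'})<\La^{-2}$ have $Y_{Q'}\le0$. Let $\theta\in[e^j,e^j\vartheta]$. On $E_j$, by Lemma~\ref{cost}, the score $(\Psi(\theta T)-a)/\fd$ of $Q$ is at least $y_j+1-0.11e^jN/\theta-o(1)$. Every other island has score at most $y_j/2+o(1)$, or at most $y_j-0.65e^jN/\theta+o(1)$. So $Q$ is the only leading island throughout $[e^jT,e^j\vartheta T]$. By Proposition~\ref{profile}(b), at $t=e^jT$ we have
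$$R_\eps(t)\ge(\vartheta-1)t\ge\tfrac12Mth(t).$$

\emph{Step 2: the probability of $E_j$.} By \eqref{Fbar}, the expected number of tiles violating the first condition on $Y_{Q'}$ is at most $C(e^jN)^d(e^j\vartheta)^{-d/2+o(1)}=o(1)$. For the second condition it is at most
$$C\bar F(y_j)\int_{\R^d}e^{-\alpha(x)/(8e^j\vartheta)}\dd x+\La^C\bar F(N^2)\le C.$$
The tiles are independent, and different choices of $Q$ give disjoint events. Hence
$$\PP(E_j)\ge c(e^jN)^d\bar F(y_j+1)\ge c(N/\vartheta)^d.$$
The events $E_j$ are also disjoint. Indeed, for $j<j'$ the tile $Q$ of $E_j$ violates the first condition of $E_{j'}$. So their union has probability at least $cN(N/\vartheta)^d$.

\emph{Step 3: independence.} This union depends only on the potential in $\{T\La^{-C}\le|z|\le T\La^C\}$. For large $K'$ these regions are disjoint for distinct $i$. By \eqref{div} and the second Borel--Cantelli lemma, the union occurs for infinitely many $i$ almost surely. By Step~1 the upper limit is at least $M/2$, and $M$ was arbitrary.
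\end{proof}

\begin{rem}
In~\cite{MOS} the residual lifetime is the time until the peak $X_t$ next moves. If $G'\to\infty$, Theorem~\ref{strong} also holds for that definition, with the same proof. Indeed, $X_t$ always lies in a leading island, and it equals $Z_k$ while $Q_k$ is the only one.
\end{rem}

\begin{thebibliography}{99}\small
\bibitem{vdBK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).
\bibitem{BK} M.~Biskup and W.~K\"onig. Eigenvalue order statistics for random Schr\"odinger operators with doubly-exponential tails. \emph{Comm. Math. Phys.} 341 (2016).
\bibitem{BKS} M.~Biskup, W.~K\"onig and R.~S.~dos Santos. Mass concentration and aging in the parabolic Anderson model with doubly-exponential tails. \emph{Probab. Theory Related Fields} 171 (2018).
\bibitem{DX} J.~Ding and C.~Xu. Localization for random walks among random obstacles in a single Euclidean ball. arXiv:1807.08168.
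\bibitem{FM} A.~Fiodorov and S.~Muirhead. Complete localisation and exponential shape of the parabolic Anderson model with Weibull potential field. \emph{Electron. J. Probab.} 19 (2014).
\bibitem{GKM} J.~G\"artner, W.~K\"onig and S.~Molchanov. Geometric characterization of intermittency in the parabolic Anderson model. \emph{Ann. Probab.} 35 (2007).
\bibitem{Gr} G.~Grimmett. \emph{Percolation}, 2nd edition. Springer, 1999.
\bibitem{HKM} R.~van der Hofstad, W.~K\"onig and P.~M\"orters. The universality classes in the parabolic Anderson model. \emph{Comm. Math. Phys.} 267 (2006).
\bibitem{HMS} R.~van der Hofstad, P.~M\"orters and N.~Sidorova. Weak and almost sure limits for the parabolic Anderson model with heavy tailed potentials. \emph{Ann. Appl. Probab.} 18 (2008).
\bibitem{KLMS} W.~K\"onig, H.~Lacoin, P.~M\"orters and N.~Sidorova. A two cities theorem for the parabolic Anderson model. \emph{Ann. Probab.} 37 (2009).
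\bibitem{MOS} P.~M\"orters, M.~Ortgiese and N.~Sidorova. Ageing in the parabolic Anderson model. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 47 (2011), 969--1000.
\bibitem{S26} N.~Sidorova. Full asymptotics for the parabolic Anderson model with Pareto potential in the heaviest-tailed regime. arXiv:2609.39663.
\bibitem{ST} N.~Sidorova and A.~Twarowski. Localisation and ageing in the parabolic Anderson model with Weibull potential. \emph{Ann. Probab.} 42 (2014), 1666--1698.
\bibitem{Z} M.~P.~W.~Zerner. Directional decay of the Green's function for a random nonnegative potential on $\Z^d$. \emph{Ann. Appl. Probab.} 8 (1998), 246--280.
\end{thebibliography}

\end{document}
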